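\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[body={15cm,21.5cm},centering]{geometry}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\varepsilon}
\newcommand{\ho}{\mathrm{hom}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\expec}[1]{\left\langle #1\right\rangle}
\newcommand{\step}[1]{\medskip\noindent\textit{Step} #1.}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\gap}{gap}
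\DeclareMathOperator*{\osc}{osc}

\title[Non-convex stochastic homogenization]
{Convergence rates in the stochastic homogenization of non-convex integral functionals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}
\begin{minipage}{13cm}
\small
\noindent{\bf Abstract.}
We prove a rate of convergence in the homogenization of vectorial integral functionals with $p$-growth, without any convexity assumption. The energy density may be periodic, or random with a spectral gap or an algebraic mixing rate. The cell formula on a cube of side $L$ converges at the rate $(\log L)^{-\alpha}$, and the minimal energies of Dirichlet problems converge at the rate $|\log\e|^{-\alpha}$. The logarithm cannot be avoided: in every dimension $d\ge3$ we give an energy density for which the error in the cell formula is at least $c(\log L)^{-18}$. The main step is a stability theorem for quasiconvexity, which says that Morrey's inequality holds approximately for all Lipschitz test functions once it does for test functions with a bounded range of scales. It also yields a rate for the finite element approximation of arbitrary quasiconvex envelopes.
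\end{minipage}
\end{center}

\section{Introduction}

\noindent This article is concerned with the homogenization of the functionals
\[
E_\e(u)=\int_D W\Big(\frac x\e,\nabla u(x)\Big)dx,\qquad u:D\subset\R^d\to\R^m,
\]
when the stationary random energy density $W$ is not convex in its second argument. This is the typical situation in nonlinear elasticity and in models of phase transitions in solids. The qualitative theory is due to Braides \cite{Br} and M\"uller \cite{Mu87} for periodic $W$. For random $W$ it is due to Dal Maso and Modica \cite{DM} in the convex case and to Messaoudi and Michaille \cite{MM} in general. Under growth conditions of order $p>1$, the functionals $E_\e$ $\Gamma$-converge to $E_\ho(u)=\int_DW_\ho(\nabla u)$, where
\begin{equation}\label{eq:cell-intro}
W_\ho(F)=\lim_{L\uparrow\infty}\ \inf_{\zeta\in W^{1,p}_0((0,L)^d)}\ \fint_{(0,L)^d}W(x,F+\nabla\zeta)\,dx .
\end{equation}
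M\"uller showed that the limit in $L$ is needed even for periodic $W$, since a material may lower its energy by buckling over many periods. We ask how large $L$ has to be.

\medskip
\noindent For quadratic $W$ the approximation of the homogenized coefficients is well understood. Gloria and Otto \cite{GO} split the error into a random and a systematic part, and estimated both optimally under a spectral gap assumption; see also \cite{GNO,AKM}, and \cite{AKL} for the dependence on the contrast. Armstrong and Smart \cite{AS} obtained algebraic rates for uniformly convex $W$, and optimal rates for monotone operators were proved in \cite{FN,CG}. These works rely on sensitivity estimates for a unique corrector or on convex duality, and neither is available without convexity. The quantitative results we know for non-convex $W$ concern deformations close to rotations \cite{NS,NSV}, where the problem reduces to a convex one. To our knowledge no rate in \eqref{eq:cell-intro} was known for general $W$, not even in the periodic case.

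\medskip
\noindent We show that \eqref{eq:cell-intro} always converges at a logarithmic rate (Theorem~\ref{th:cell}), that the same rate holds for the $\Gamma$-convergence (Theorem~\ref{th:gamma}), and that no algebraic rate holds in general (Theorem~\ref{th:lower}). Thus the size of a representative volume for accuracy $\delta$ is at most $\exp(\delta^{-C})$, and can be as large as $\exp(\delta^{-c})$. The slow convergence is entirely due to the systematic error.

\medskip
\noindent The difficulty is the following. The expected energy of the cell problem decreases along dyadic scales, so it is almost constant on long ranges of scales. One has to exclude a later drop, caused by a microstructure that is much larger and more complex than those seen so far. In other words one has to show that an energy density is almost quasiconvex. Quasiconvexity cannot be checked on laminates \cite{Sv}, nor by a local condition \cite{Kr}. Proposition~\ref{prop:stab} below shows that it can be checked, up to an error $\delta$, on test functions whose smallest and largest scales have ratio $\exp(\delta^{-C})$. The main point of its proof is that errors must not accumulate over an unbounded number of scales. We achieve this by superposing many randomly translated copies of a weak test function, which turns an absolute error into an error proportional to the Dirichlet energy.

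\medskip
\noindent Several other devices are borrowed. The search for a range of scales on which a subadditive quantity is almost constant is central in \cite{AS,AKM}. That Lipschitz maps are almost affine on most scales goes back to Dorronsoro \cite{Do}. Our truncation lemma follows the way Lewis \cite{Le} uses the Lipschitz truncation of Acerbi and Fusco \cite{AF}. The example of Theorem~\ref{th:lower} is a degenerate relative of Tartar's four-point configuration \cite{Ta}, and we analyse it with dyadic martingales, as M\"uller did for diagonal matrices in \cite{Mu99}. For Tartar's configuration itself, discretized or singularly perturbed, the energy is known to decay more slowly than any power, roughly like $\exp(-c\sqrt{\log L})$; see Chipot \cite{Ch} and R\"uland and Tribuzio \cite{RT}.

\bigskip
\noindent We use the following notation.
\begin{itemize}
\item $d\ge2$, $m\ge1$, $\M=\R^{m\times d}$, $n=md$, and $Q_L=(0,L)^d$.
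\item $\expec{\cdot}$ is the expectation with respect to the law of $W$.
\item $\|\cdot\|_{q,Q}=(\fint_Q|\cdot|^q)^{1/q}$. For periodic functions $Q$ is a period cube, and is omitted.
\item $C$, $c$ and the constants implied by $\lesssim$, $\gtrsim$, $\gg$ depend only on $d,m,p$ and on the parameters $\lambda,\rho$ below, unless stated otherwise.
\item For $\theta\in(0,1]$, a \emph{$\theta$-cut-off} of a cube $Q$ of side $R$ is a function $\chi\in C_c^\infty(Q;[0,1])$ that equals $1$ outside a boundary layer of measure $\lesssim\theta|Q|$ and satisfies $|\nabla^k\chi|\lesssim(\theta R)^{-k}$ for $k=1,2$.
\item For a Lipschitz map $U$ on $\R^d$, $U_r$ is its convolution with the Gaussian whose Fourier multiplier is $e^{-r^2|\xi|^2}$.
\end{itemize}

\section{Main results}

\subsection{General framework}

Fix $p\in(1,\infty)$ and $\lambda\in(0,1]$. Let $\Omega$ be the set of Carath\'eodory functions $W:\R^d\times\M\to[0,\infty)$ such that
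\begin{gather}
\lambda|F|^p-\lambda^{-1}\le W(x,F)\le\lambda^{-1}(1+|F|)^p,\label{eq:growth}\\
|W(x,F)-W(x,F')|\le\lambda^{-1}(1+|F|+|F'|)^{p-1}|F-F'|.\label{eq:lip}
\end{gather}
A non-negative function is \emph{admissible} if it satisfies these bounds with $\lambda$ replaced by a constant $c>0$. For $V\subset\R^d$, let $\mathcal F(V)$ be the $\sigma$-algebra generated by the maps $W\mapsto\int_{V'}W(x,F)dx$, where $V'\subset V$ is a bounded Borel set and $F\in\M$. An \emph{ensemble} is a probability measure on $(\Omega,\mathcal F(\R^d))$ that is invariant under translations by $\Z^d$.

\begin{defi}\label{def:erg}
An ensemble is \emph{quantitatively ergodic} if one of the following holds for some $\rho\in(0,1]$.

\noindent(SG) For every bounded random variable $X$,
\[
\mathrm{var}[X]\le\frac1\rho\int_{\R^d}\Big\langle\Big(\osc_{W|_{B_{1/\rho}(z)}}X\Big)^2\Big\rangle dz,
\]
where the oscillation is taken over all elements of $\Omega$ that agree with $W$ outside the ball $B_{1/\rho}(z)$, and the expectation is an outer one.

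\noindent(Mix) If $Q,Q'$ are cubes of side $r\ge1$ at distance $R\ge r$, and $X,X'$ are bounded by $1$ and measurable for $\mathcal F(Q)$ and $\mathcal F(Q')$ respectively, then $|\mathrm{cov}[X;X']|\le\rho^{-1}(r/R)^\rho$.
\end{defi}

\noindent Condition (SG) is the spectral gap assumption of \cite{GO}, and holds for Poisson inclusions. Condition (Mix) holds under a finite range of dependence. A deterministic $\Z^d$-periodic $W$ satisfies both.

For a cube $Q$, $F\in\M$ and $L\in\N$ we set
\[
\nu(Q,F)=\inf_{\zeta\in W_0^{1,p}(Q)}\fint_QW(x,F+\nabla\zeta),\qquad
W_L(F)=\expec{\nu(Q_L,F)},\qquad W_\ho=\inf_{L}W_L .
\]
Infima of this kind are measurable, by \eqref{eq:lip} and the separability of $W^{1,p}_0$. We record three elementary facts.

First, by \eqref{eq:growth}, a competitor $\zeta$ that is optimal for $\nu(Q,F)$ up to $\iota\in(0,1]$ satisfies $\|\nabla\zeta\|_{p,Q}\lesssim1+|F|$. By \eqref{eq:lip} and H\"older's inequality, for every $\psi\in W^{1,p}(Q)$ it also satisfies
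\begin{equation}\label{eq:glue}
\fint_QW(x,\nabla\psi+\nabla\zeta)\le\nu(Q,F)+\iota+C\big(1+|F|+\|\nabla\psi\|_{p,Q}\big)^{p-1}\|\nabla\psi-F\|_{p,Q}.
\end{equation}
Together with Jensen's inequality this shows that $\nu(Q,\cdot)$, $W_L$ and $W_\ho$ are admissible.

Second, if $Q$ is partitioned into equal cubes, then $\nu(Q,F)$ is at most the average of $\nu$ over these cubes. Packing $Q_{L'}$ with translates of $Q_L$ we get
\begin{equation}\label{eq:subadd}
W_{L'}\le W_L\ \text{ if $L$ divides $L'$},\qquad W_{L'}(F)\le W_L(F)+C\tfrac L{L'}(1+|F|)^p\ \text{ if }L\le L'.
\end{equation}
In particular $W_L\to W_\ho$.

Third, for $t\ge1$ the map $W\mapsto t^{-p}W(\cdot,t\,\cdot)$ preserves $\Omega$ and the conditions of Definition~\ref{def:erg}. Taking $t=1+|F|$, estimates with the prefactor $(1+|F|)^p$ need only be proved for $|F|\le1$.

\subsection{Statement of the main results}

The first result is a rate for the cell formula.

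\begin{theo}\label{th:cell}
There is $\alpha=\alpha(d,m,p,\lambda)\in(0,1]$ such that for every quantitatively ergodic ensemble, every $F\in\M$ and every integer $L\ge2$,
\begin{equation}\label{eq:main}
0\le W_L(F)-W_\ho(F)\le\expec{|\nu(Q_L,F)-W_\ho(F)|}\lesssim(1+|F|)^p(\log L)^{-\alpha}.
\end{equation}
\end{theo}

\noindent Under (SG) the random error $\nu(Q_L,F)-W_L(F)$ is algebraically small, by Lemma~\ref{lem:avg} below. The logarithm comes from the systematic error $W_L-W_\ho$.

Minimizers of $E_\e$ need not exist, and those of $E_\ho$ need not be unique. We therefore state the homogenization error as a quantitative form of $\Gamma$-convergence.

\begin{theo}\label{th:gamma}
Consider a quantitatively ergodic ensemble, a bounded Lipschitz domain $D$ and a Lipschitz map $u_0:\R^d\to\R^m$, and let $\mathcal A=u_0+W_0^{1,p}(D)$. There are $\alpha'>0$ and, for small $\e>0$, random variables $X_\e\ge0$ with $\expec{X_\e}\lesssim|\log\e|^{-\alpha'}$, such that for every $u\in\mathcal A$ there exist $u',u''\in\mathcal A$ with
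\begin{align}
\|u'-u\|_{L^1(D)}+\big(E_\ho(u')-E_\e(u)\big)_+&\le X_\e\big(1+\|\nabla u\|_{L^p(D)}^p\big),\label{eq:liminf}\\
\|u''-u\|_{L^1(D)}+\big(E_\e(u'')-E_\ho(u)\big)_+&\le X_\e\big(1+\|\nabla u\|_{L^p(D)}^p\big).\label{eq:limsup}
\end{align}
In particular, for every force $q\in L^\infty(D;\R^m)$,
\begin{equation}\label{eq:minima}
\Big\langle\Big|\inf_{u\in\mathcal A}\Big(E_\e(u)-\int_Dq\cdot u\Big)-\inf_{u\in\mathcal A}\Big(E_\ho(u)-\int_Dq\cdot u\Big)\Big|\Big\rangle\lesssim|\log\e|^{-\alpha'}.
\end{equation}
Here $\alpha'$ also depends on $D$, and the constants also depend on $D$, $u_0$ and $q$.
\end{theo}

\noindent The method also applies to the relaxation of a homogeneous energy $f$. Its quasiconvex envelope is $f^{\rm qc}(F)=\inf_{\zeta\in W_0^{1,p}(Q_1)}\int_{Q_1}f(F+\nabla\zeta)$, see \cite{Da}. Let $f_L(F)$ be the same infimum taken over continuous functions that are affine on each simplex of the standard (Kuhn) triangulation of mesh size $1/L$.

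\begin{corollary}\label{cor:fem}
There is $\alpha=\alpha(d,m,p,\lambda)>0$ such that for every $f\in\Omega$ that does not depend on $x$, and all $F\in\M$ and $L\ge2$,
\[
0\le f_L(F)-f^{\rm qc}(F)\lesssim(1+|F|)^p(\log L)^{-\alpha}.
\]
\end{corollary}

\noindent Hence $f^{\rm qc}(F)$ is determined to any prescribed accuracy by a finite-dimensional minimization whose size is bounded a priori. Error estimates were known for particular multi-well energies \cite{Ch} and for the rank-one convex envelope \cite{DW}.

\subsection{An example with a logarithmic error}

Let $d\ge3$, $p=2$ and $m=3+6d$. We write maps as $(u,w_1,w_2,w_3)$, with $u$ valued in $\R^3$ and $w_i$ in $\R^{2d}$, and their gradients as $(F,G)=(F,G_1,G_2,G_3)$. For $z\in\R^3$, let $\diag z\in\R^{3\times d}$ have the entries $z_i$ in the positions $(i,i)$ and zeros elsewhere. With $\one=(1,1,1)$, set
\[
\mathcal Z=\{t\one-e_i:\ 0\le t\le1,\ i=1,2,3\}\cup\{\one\},\qquad
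\sigma(x)=(\cos2\pi x_k,\sin2\pi x_k)_{1\le k\le d},
\]
\begin{equation}\label{eq:example}
W(x,F,G)=\dist^2(F,\diag\mathcal Z)+\sum_{i=1}^3|G_i-F_{ii}\nabla\sigma(x)|^2 .
\end{equation}
This function is $\Z^d$-periodic and belongs to $\Omega$ for some $\lambda=\lambda(d)$. The first term forces a laminate of infinite order. The second one prevents oscillations of $F_{ii}$ below the scale of the period.

\begin{theo}\label{th:lower}
For the energy density \eqref{eq:example} we have $W_\ho(0)=0$ and, for $L\gg1$,
\[
\nu(Q_L,0)\gtrsim(\log L)^{-18}.
\]
\end{theo}

\noindent By comparison, the same holds after multiplying \eqref{eq:example} by any stationary random field with values in $[1,2]$, for instance a random checkerboard.

\begin{rem}
The exponents in Theorems~\ref{th:cell} and~\ref{th:lower} are not optimized and do not match, and we prove no lower bound for $d=2$. The upper bound in \eqref{eq:growth} excludes energies that blow up as $\det F\downarrow0$.
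\end{rem}

\subsection{Structure of the proofs and auxiliary results}

For $K\ge1$ and a smooth $\Z^d$-periodic map $\varphi:\R^d\to\R^m$, set
\[
[\varphi]_K=1+\|\nabla\varphi\|_p+K^{-1}\|\nabla^2\varphi\|_p .
\]
A bound on $[\varphi]_K$ means that $\varphi$ lives essentially on scales between $1/K$ and $1$. We fix the exponents
\[
a=3(p+1)(2p+3),\qquad b=(n+1)a .
\]
The core of the article is the following deterministic statement.

\begin{prop}[stability of quasiconvexity]\label{prop:stab}
Let $f:\M\to\R$ be admissible, $\Lambda\ge2$ and $K\ge\exp(\Lambda^a)$. Assume that for all $|F|\le2\Lambda$ and all smooth $\Z^d$-periodic $\varphi$,
\begin{equation}\label{eq:test}
\fint_{Q_1}f(F+\nabla\varphi)\ge f(F)-\Lambda^{-a}[\varphi]_K^p .
\end{equation}
Let $U:\R^d\to\R^m$ be any Lipschitz map with $|\nabla U|\le\Lambda$ whose gradient is periodic, with period cube $T$. Then
\[
\fint_Tf(\nabla U)\ge f\Big(\fint_T\nabla U\Big)-C\Lambda^{-1}.
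\]
\end{prop}

\noindent The next lemma provides \eqref{eq:test} for $f=W_L$ whenever $W_L$ and $W_{K^3L}$ are close.

\begin{lemma}\label{lem:test}
For all $K,L\in\N$, $F\in\M$ and smooth $\Z^d$-periodic $\varphi$,
\[
W_{K^3L}(F)\le\fint_{Q_1}W_L(F+\nabla\varphi)+CK^{-1}\big(|F|+[\varphi]_K\big)^p .
\]
\end{lemma}

\noindent Letting $K\uparrow\infty$ and then $L\uparrow\infty$, we recover that $W_\ho$ is quasiconvex. Two deterministic lemmas bound the energy of an arbitrary map from below. The first reduces matters to Lipschitz maps.

\begin{lemma}\label{lem:trunc}
Let $D$ be a bounded Lipschitz domain and $W$ admissible. There is $\gamma\in(0,1]$ with the following property. If $u_0$ is Lipschitz, $\zeta\in W_0^{1,p}(D)$ and $\Lambda\gg(1+\|\nabla u_0\|_\infty)^2$, then there is $\zeta'\in W_0^{1,\infty}(D)$ such that $|\nabla u_0+\nabla\zeta'|\le\Lambda$ and
\[
\int_D|\nabla\zeta'-\nabla\zeta|+\Big(\int_DW(x,\nabla u_0+\nabla\zeta')-\int_DW(x,\nabla u_0+\nabla\zeta)\Big)_+\lesssim\Lambda^{-\gamma}\int_D|\nabla\zeta|^p .
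\]
The exponent and the constants depend on $d,m,p,\lambda$ and on $D$ up to translations and dilations.
\end{lemma}

\noindent The second finds a scale on which a Lipschitz map can be compared with cell problems. From now on we write
\[
N=N(\Lambda)=\lceil\Lambda^{2(p+1)^2}\rceil .
\]

\begin{lemma}\label{lem:scale}
Let $W$ be admissible, let $\Lambda,U,T$ be as in Proposition~\ref{prop:stab}, and let $\calS=\{2^i\ell_0:0\le i<N\}$ for some $\ell_0>0$. There is $\ell\in\calS$ such that for every family $\calQ$ of disjoint cubes of side $\ell$ in $T$, and with $F_Q=\fint_Q\nabla U_\ell$,
\begin{align}
\sum_{Q\in\calQ}\int_Q|\nabla U_\ell-F_Q|^p&\lesssim\Lambda^{-p^2}|T|,\label{eq:flat}\\
\sum_{Q\in\calQ}|Q|\,\nu(Q,F_Q)&\le\sum_{Q\in\calQ}\int_QW(x,\nabla U)+C\Lambda^{-1}|T|.\label{eq:below}
\end{align}
\end{lemma}

\noindent Quantitative ergodicity enters only through the last lemma.

\begin{lemma}\label{lem:avg}
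For a quantitatively ergodic ensemble there is $\beta>0$, depending only on $d,m,p,\lambda,\rho$, such that for all $r,k\in\N$ and $F\in\M$,
\[
\Big\langle\Big|k^{-d}\sum_{y\in\{0,\dots,k-1\}^d}\nu(ry+Q_r,F)-W_r(F)\Big|\Big\rangle\lesssim(1+|F|)^pk^{-\beta}.
\]
Under {\rm(SG)} one may replace $k^{-\beta}$ by $(kr)^{-\beta}$.
\end{lemma}

\noindent The four lemmas are proved in the appendix.

\section{Proofs of the upper bounds}

\noindent We shall use the function
\begin{equation}\label{eq:h}
h(t)=t^{-2}(1-e^{-t^2})^2+t^2e^{-2t^2}\lesssim\min\{t^2,t^{-2}\},\qquad t>0 .
\end{equation}

\subsection{Proof of Proposition~\ref{prop:stab}}

Set
\[
\eta=\Lambda^{-a},\qquad\delta=\Lambda^{-p},\qquad\theta=\Lambda^{-2p-2},\qquad\mu=\delta^{-1}\Lambda^{p-1},\qquad B=C_0\Lambda/\theta,
\]
where $C_0=C_0(d,m)\ge1$ is fixed in Step~3. Note that
\begin{equation}\label{eq:param}
\mu\theta=\Lambda^{-3},\qquad\delta^{-2}B^p\eta^{1/3}=C_0^p\Lambda^{-3},\qquad\theta^{-p-2}\le\Lambda^a\le\log K .
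\end{equation}
We regularize $f$ in Step~1 and make the error in \eqref{eq:test} quadratic in Step~2. Step~3 treats one band of scales, and Step~4 sums over the bands.

\step{1} Regularization.

\noindent Let $g$ be the convolution of $f$ with a smooth probability density supported in the ball of radius $\delta$. By \eqref{eq:lip}, $|g-f|\lesssim\Lambda^{-1}$ on $\{|F|\le\Lambda\}$, and
\[
|D^kg(F)|\lesssim\delta^{1-k}(1+|F|)^{p-1},\qquad k=1,2,3 .
\]
Averaging \eqref{eq:test} in $F$ shows that $g$ satisfies \eqref{eq:test} for $|F|\le\Lambda$. It suffices to prove the claim for $g$. Define
\[
\Gamma(F,Z)=g(F+Z)-g(F)-Dg(F)Z .
\]
For $|F|,|F'|\le\Lambda$ and $S,Z\in\M$, Taylor's formula gives
\begin{align}
|\Gamma(F,Z)|&\lesssim\delta^{-1}(\Lambda+|Z|)^{p-1}|Z|^2,\label{eq:Ga}\\
|\Gamma(F,Z)-\Gamma(F',Z)|&\lesssim\mu|F-F'||Z|\qquad\text{if }|Z|\le2\Lambda,\label{eq:Gb}\\
|\Gamma(F+S,Z)-\Gamma(F,Z)|&\lesssim\delta^{-2}(\Lambda+|S|+|Z|)^{p-1}|S||Z|^2.\label{eq:Gc}
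\end{align}

\step{2} Amplification by random translations.

\noindent Let $|F|\le\Lambda$, let $\varphi$ be smooth and $\Z^d$-periodic, and assume that $Y=(\nabla\varphi,K^{-1}\nabla^2\varphi)$ satisfies $|Y|\le B$. We claim that
\begin{equation}\label{eq:quad}
\fint_{Q_1}\Gamma(F,\nabla\varphi)\ge-C\Lambda^{-3}\|Y\|_2^2 .
\end{equation}
Let $s=\|Y\|_2^2$, which we may assume positive, and $\tau=\eta^{2/3}$. Since $\nabla\varphi$ has mean zero, the left-hand side equals $\fint g(F+\nabla\varphi)-g(F)$. If $s\ge\tau$, then \eqref{eq:test} bounds it from below by $-C\eta B^p\ge-C\eta^{1/3}B^ps$, and \eqref{eq:quad} follows from \eqref{eq:param}.

Assume now that $s<\tau$, and let $I=\lceil\tau/s\rceil$, so that $\tau\le Is\le2\tau\le2$. Let $x_1,\dots,x_I$ be independent and uniformly distributed in $Q_1$, denote the corresponding expectation by $\E$, and set
\[
\Phi=\sum_{i=1}^I\varphi(\cdot+x_i).
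\]
For fixed $x$ the variables $Y(x+x_i)$ are independent, centered and bounded by $B$. They have second moment $s$, and their law does not depend on $x$. By Rosenthal's inequality \cite{Ro}, for $q\ge2$ and $k\le I$,
\begin{equation}\label{eq:ros}
\E\Big|\sum_{i\le k}Y(x+x_i)\Big|^q\le C(q)\big((Is)^{q/2}+B^{q-2}Is\big)\le C(q)B^q .
\end{equation}
By Jensen's inequality the bound $C(q)B^q$ holds for all $q>0$. In particular $\E[\Phi]_K^p\lesssim B^p$. Let $Z_i=\nabla\varphi(x_i)$ and $S_k=Z_1+\dots+Z_k$. We apply \eqref{eq:test} to $g$ and $\Phi$, take the expectation, and telescope as in Lindeberg's method:
\[
-C\eta B^p\le\E g(F+S_I)-g(F)=\sum_{k=1}^I\E\,\Gamma(F+S_{k-1},Z_k).
\]
Here we used that $Z_k$ is centered and independent of $S_{k-1}$. By \eqref{eq:Gc}, independence, the Cauchy--Schwarz inequality, \eqref{eq:ros} and $\E|S_{k-1}|^2\le2\tau$,
\[
\E|\Gamma(F+S_{k-1},Z_k)-\Gamma(F,Z_k)|\lesssim\delta^{-2}s\,\E\big[(B+|S_{k-1}|)^{p-1}|S_{k-1}|\big]\lesssim\delta^{-2}B^{p-1}\tau^{1/2}s .
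\]
Since $\E\Gamma(F,Z_k)=\fint\Gamma(F,\nabla\varphi)$ and $1/I\le s/\tau$, dividing by $I$ gives
\[
\fint_{Q_1}\Gamma(F,\nabla\varphi)\ge-C\big(\eta\tau^{-1}B^p+\delta^{-2}B^{p-1}\tau^{1/2}\big)s\ge-C\delta^{-2}B^p\eta^{1/3}s .
\]
By \eqref{eq:param} this is \eqref{eq:quad}.

\step{3} One band of scales.

\noindent Let $R>0$, $r=R/K$, $v=U_R$ and $w=U_r-U_R$. The maps $w$ and $\nabla v$ are periodic, and
\begin{equation}\label{eq:wbounds}
|\nabla v|\le\Lambda,\qquad|\nabla w|\le2\Lambda,\qquad|w|\lesssim\Lambda R,\qquad|\nabla^2w|\lesssim\Lambda/r .
\end{equation}
Define
\[
A(R)=\|\nabla w\|_2^2+r^2\|\nabla^2w\|_2^2,\qquad J(R)=R^{-2}\|w\|_2^2+R^2\|\nabla^2v\|_2^2 .
\]
Thus $A$ measures the energy in the whole band, and $J$ only the energy near its upper end. We claim that
\begin{equation}\label{eq:band}
\fint_Tg(\nabla U_r)-\fint_Tg(\nabla U_R)\ge-C\Lambda^{-3}\big(A(R)+\theta^{-p-2}J(R)\big).
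\end{equation}
The left-hand side equals $\fint_TDg(\nabla v)\nabla w+\fint_T\Gamma(\nabla v,\nabla w)$. An integration by parts bounds the first term:
\begin{equation}\label{eq:first}
\Big|\fint_TDg(\nabla v)\nabla w\Big|\lesssim\mu\|\nabla^2v\|_2\|w\|_2\le\mu J .
\end{equation}

For the second term, fix a $\theta$-cut-off $\chi$ of $Q_R$, with boundary layer $\Sigma$. For $y\in T$ let $\varphi_y=\chi(\cdot-y)w$, which is compactly supported in $y+Q_R$. Since $r\le\theta R$,
\[
|(\nabla\varphi_y,r\nabla^2\varphi_y)|\lesssim|\nabla w|+r|\nabla^2w|+\frac{|w|}{\theta R}\lesssim\frac\Lambda\theta .
\]
We choose $C_0$ so that the left-hand side is at most $B$. We apply \eqref{eq:quad}, with $F=\nabla v(y)$, to the periodic extension of $R^{-1}\varphi_y(y+R\,\cdot)|_{Q_1}$, and then average over $y$. This gives
\begin{equation}\label{eq:local}
\fint_T\fint_{y+Q_R}\Gamma(\nabla v(y),\nabla\varphi_y(x))\,dx\,dy\ge-C\Lambda^{-3}(A+\theta^{-2}J).
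\end{equation}

Next we remove the cut-off. Outside $y+\Sigma$ we have $\nabla\varphi_y=\nabla w$. On $y+\Sigma$ we have $|\nabla\varphi_y|\lesssim|\nabla w|+\omega$, where $\omega=|w|/(\theta R)\lesssim\Lambda/\theta$. If $\omega>\Lambda$ then $|\nabla w|\le2\omega$. Distinguishing the cases $\omega\le\Lambda$ and $\omega>\Lambda$ in \eqref{eq:Ga}, we find
\[
|\Gamma(\nabla v(y),\nabla\varphi_y)|+|\Gamma(\nabla v(y),\nabla w)|\lesssim\mu|\nabla w|^2+\mu\theta^{1-p}\omega^2 .
\]
Since $|\Sigma|\lesssim\theta R^d$, replacing $\nabla\varphi_y$ by $\nabla w$ in \eqref{eq:local} costs at most $C\mu(\theta A+\theta^{-p-1}J)$.

Finally we replace $\nabla v(y)$ by $\nabla v(x)$. We have $\fint_T\fint_{y+Q_R}|\nabla v(x)-\nabla v(y)|^2dxdy\le dR^2\|\nabla^2v\|_2^2$. By \eqref{eq:Gb} the cost is therefore at most $C\mu\sqrt{AJ}\le C\mu(\theta A+\theta^{-1}J)$.

After these two replacements the left-hand side of \eqref{eq:local} is $\fint_T\Gamma(\nabla v,\nabla w)$. Since $\mu\theta=\Lambda^{-3}$, the two costs and \eqref{eq:first} are bounded by $C\Lambda^{-3}(A+\theta^{-p-2}J)$. This proves \eqref{eq:band}.

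\step{4} Summation over randomly shifted bands.

\noindent For $t\in[0,1]$ and $j\in\Z$ let $R_j=K^{j+t}$. For $\xi\ne0$ the multipliers
$m_j(\xi)=e^{-R_{j-1}^2|\xi|^2}-e^{-R_j^2|\xi|^2}$
are non-negative and sum to $1$. They also satisfy $m_j\le1$, $R_{j-1}^2|\xi|^2m_j\le1$ and $m_j\le1-e^{-R_j^2|\xi|^2}$. Let $c(\xi)$ be the Fourier coefficients of $\nabla U$, so that $\sum|c(\xi)|^2\le\Lambda^2$. By Plancherel's theorem,
\[
\sum_jA(R_j)\le2\Lambda^2,\qquad J(R_j)\le\sum_{\xi\ne0}h(R_j|\xi|)\,|c(\xi)|^2 .
\]
By \eqref{eq:h}, for every $\xi\ne0$,
\[
\int_0^1\sum_jh(K^{j+t}|\xi|)\,dt=\frac1{\log K}\int_0^\infty h(s)\frac{ds}s\lesssim\frac1{\log K}.
\]
So we can choose $t$ such that $\sum_jJ(R_j)\lesssim\Lambda^2/\log K$. In $L^2(T)$, $\nabla U_{R_j}$ tends to $\nabla U$ as $j\downarrow-\infty$, and to $\fint_T\nabla U$ as $j\uparrow\infty$. Summing \eqref{eq:band} over $R=R_j$ and using \eqref{eq:param}, we obtain
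\[
\fint_Tg(\nabla U)-g\Big(\fint_T\nabla U\Big)\ge-C\Lambda^{-1}\Big(1+\frac{\theta^{-p-2}}{\log K}\Big)\ge-C\Lambda^{-1}.
\]
This completes the proof.\qed

\subsection{Proof of Theorem~\ref{th:cell}}

Let $\Lambda\gg1$, and set $K=2^{\lceil\Lambda^b\rceil}$ and $L_j=K^{3j}$ for $j\ge0$. Then $K\ge\exp(\Lambda^a)$ and $K\ge2^N$.

\step{1} A range of scales on which the energy is almost constant.

\noindent We claim that there is $j$ such that, with $\kappa=(n+1)(p+b)+b$,
\begin{equation}\label{eq:plateau}
\log L_{j+1}\lesssim\Lambda^\kappa,\qquad\sup_{|F|\le2\Lambda}\big(W_{L_j}(F)-W_{L_{j+1}}(F)\big)\le\Lambda^{-b}.
\end{equation}
By \eqref{eq:subadd} the functions $\Delta_j=W_{L_j}-W_{L_{j+1}}$ are non-negative. On the ball $\{|F|\le3\Lambda\}$ they are $C\Lambda^{p-1}$-Lipschitz and their sum is $\lesssim\Lambda^p$. Their integrals over this ball therefore add up to at most $C\Lambda^{p+n}$. If $\Delta_j(F)>\Lambda^{-b}$ for some $|F|\le2\Lambda$, then the integral of $\Delta_j$ is $\gtrsim\Lambda^{-b}(\Lambda^{1-p-b})^n$. This can happen for at most $C\Lambda^{(n+1)(p+b)}$ indices, and \eqref{eq:plateau} follows.

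\step{2} Approximate quasiconvexity of $W_{L_j}$.

\noindent By Lemma~\ref{lem:test} and \eqref{eq:plateau}, for $|F|\le2\Lambda$ and all smooth periodic $\varphi$,
\[
\fint_{Q_1}W_{L_j}(F+\nabla\varphi)\ge W_{L_j}(F)-\big(\Lambda^{-b}+CK^{-1}\Lambda^p\big)[\varphi]_K^p .
\]
The prefactor is at most $\Lambda^{-a}$, so Proposition~\ref{prop:stab} applies to $f=W_{L_j}$.

\step{3} Concentration, uniformly in $F$.

\noindent We start with a general observation. If $Y$ is a random $C\Lambda^{p-1}$-Lipschitz function on $\{|F|\le\Lambda\}$, then
\begin{equation}\label{eq:net}
\sup_{|F|\le\Lambda}\expec{|Y(F)|}\lesssim\Lambda^{-b}\quad\Longrightarrow\quad\Big\langle\sup_{|F|\le\Lambda}|Y(F)|\Big\rangle\lesssim\frac1{N\Lambda}.
\end{equation}
Indeed, a net of mesh $\Lambda^{-p}/N$ has $\lesssim(\Lambda^{p+1}N)^n$ points, and $\Lambda^{p+1}N\lesssim\Lambda^{a/3}$.

Let $\calS=\{2^iKL_j:0\le i<N\}$. Every $\ell\in\calS$ is a multiple of $KL_j$ and divides $L_{j+1}$. Let $|F|\le\Lambda$, and let $\bar\nu\ge\nu(Q_\ell,F)$ be the average of $\nu(\cdot,F)$ over the partition of $Q_\ell$ into cubes of side $L_j$. By \eqref{eq:subadd}, \eqref{eq:plateau} and Lemma~\ref{lem:avg},
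\begin{align*}
\expec{|\nu(Q_\ell,F)-W_{L_j}(F)|}&\le\expec{\bar\nu-\nu(Q_\ell,F)}+\expec{|\bar\nu-W_{L_j}(F)|}\\
&\le\Lambda^{-b}+C\Lambda^pK^{-\beta}\lesssim\Lambda^{-b}.
\end{align*}
Let $R$ be a multiple of $L_{j+1}$, and let $\calQ_\ell$ be the partition of $T=Q_R$ into cubes of side $\ell$. By \eqref{eq:net} and stationarity, the random variable
\[
\Xi=\sum_{\ell\in\calS}\sum_{Q\in\calQ_\ell}\frac{|Q|}{|T|}\sup_{|F|\le\Lambda}|\nu(Q,F)-W_{L_j}(F)|
\]
satisfies $\expec\Xi\lesssim\Lambda^{-1}$, uniformly in $R$.

\step{4} Lower bound on $W_\ho$.

\noindent Let $|F|\le1$ and fix a realization $W$. Lemma~\ref{lem:trunc}, applied to an almost optimal competitor, gives $U\in Fx+W_0^{1,\infty}(T)$ with
\[
|\nabla U|\le\Lambda,\qquad\fint_TW(x,\nabla U)\le\nu(T,F)+C\Lambda^{-\gamma}.
\]
We extend $U-Fx$ periodically, and take $\ell\in\calS$ from Lemma~\ref{lem:scale}. Using successively \eqref{eq:below}, the definition of $\Xi$, \eqref{eq:flat} and Step~2, we get
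\begin{align*}
\fint_TW(x,\nabla U)&\ge\sum_{Q\in\calQ_\ell}\frac{|Q|}{|T|}W_{L_j}(F_Q)-\Xi-C\Lambda^{-1}\\
&\ge\fint_TW_{L_j}(\nabla U_\ell)-\Xi-C\Lambda^{-1}\ \ge\ W_{L_j}(F)-\Xi-C\Lambda^{-1}.
\end{align*}
Hence $\nu(Q_R,F)\ge W_{L_j}(F)-\Xi-C\Lambda^{-\gamma}$ for every realization. Taking expectations and letting $R\uparrow\infty$,
\begin{equation}\label{eq:lowerW}
W_\ho(F)\ge W_{L_j}(F)-C\Lambda^{-\gamma}.
\end{equation}

\step{5} Conclusion.

\noindent We may assume that $|F|\le1$ and $L\gg1$. Choose $\Lambda=c(\log L)^{1/\kappa}$ with $c$ so small that $L_j\le\sqrt L$. By \eqref{eq:subadd} and \eqref{eq:lowerW},
\begin{equation}\label{eq:syst}
0\le W_L(F)-W_\ho(F)\lesssim(\log L)^{-\alpha},\qquad\alpha=\gamma/\kappa .
\end{equation}
Finally let $r=\lfloor\sqrt L\rfloor$ and $k=\lfloor L/r\rfloor$, and let $\bar\nu$ be the average in Lemma~\ref{lem:avg}. By subadditivity $\nu(Q_L,F)\le\bar\nu+CL^{-1/2}$. Lemma~\ref{lem:avg} and \eqref{eq:syst} at scale $r$ then give $\expec{(\nu(Q_L,F)-W_\ho(F))_+}\lesssim(\log L)^{-\alpha}$. As $\nu(Q_L,F)-W_\ho(F)$ has non-negative expectation, its negative part obeys the same bound. This proves \eqref{eq:main}.\qed

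\subsection{Proof of Theorem~\ref{th:gamma}}

In this proof constants depend on $D$ and $u_0$. We may assume that $u_0$ is compactly supported in a cube $T$ containing $\overline D$. Let $\nu_\e(Q,F)=\nu(Q/\e,F)$ be the cell energy of $W(\cdot/\e,\cdot)$.

\step{1} Definition of $X_\e$.

\noindent Let $\Lambda=|\log\e|^{\alpha/(p+b)}$, so that $N=o(|\log\e|)$. Choose $i_0$ with $\e^{-1/4}\le2^{i_0}<2\e^{-1/4}$, and set $\calS=\{\e2^{i_0+i}:0\le i<N\}$. For small $\e$ every $\ell\in\calS$ satisfies $\e^{3/4}\le\ell\le\e^{1/2}$. Let
\[
\chi_\ell=\min\{1,\ell^{-1}\dist(\cdot,\R^d\setminus D)\},
\]
and let $\calQ_\ell$ consist of the cubes of the grid $\ell\Z^d$ on which $\chi_\ell=1$. They cover $D$ up to a set of measure $\lesssim\ell$. For $Q\in\calQ_\ell$ and $|F|\le\Lambda$, Theorem~\ref{th:cell} gives $\expec{|\nu_\e(Q,F)-W_\ho(F)|}\lesssim\Lambda^p|\log\e|^{-\alpha}=\Lambda^{-b}$. By \eqref{eq:net},
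\[
\Xi=\sum_{\ell\in\calS}\sum_{Q\in\calQ_\ell}|Q|\sup_{|F|\le\Lambda}|\nu_\e(Q,F)-W_\ho(F)|
\]
satisfies $\expec\Xi\lesssim\Lambda^{-1}$. We set $X_\e=C(\Lambda^{-\gamma}+\Xi)$, with $\gamma$ from Lemma~\ref{lem:trunc}.

By that lemma, applied to $W(\cdot/\e,\cdot)$ or to $W_\ho$, and by Poincar\'e's inequality, it suffices to prove \eqref{eq:liminf} and \eqref{eq:limsup} with right-hand side $C(\Lambda^{-1}+\Xi)$ for maps $u=U\in\mathcal A$ with $|\nabla U|\le\Lambda$. We extend $U$ by $u_0$ to $T$, and then periodically. For $\ell\in\calS$ the map
\[
v_\ell=U+\chi_\ell(U_\ell-U)
\]
belongs to $\mathcal A$ and equals $U_\ell$ on the cubes of $\calQ_\ell$. It satisfies $|\nabla v_\ell|\lesssim\Lambda$ and $|v_\ell-U|\lesssim\Lambda\ell$. Note that $\Lambda^p\ell\lesssim\Lambda^{-1}$.

\step{2} Proof of \eqref{eq:liminf}.

\noindent Take $\ell$ from Lemma~\ref{lem:scale} for $W(\cdot/\e,\cdot)$, and let $u'=v_\ell$. By \eqref{eq:flat} and \eqref{eq:below},
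\[
E_\ho(u')\le\sum_{Q\in\calQ_\ell}|Q|W_\ho(F_Q)+\frac C\Lambda\le\sum_{Q\in\calQ_\ell}|Q|\nu_\e(Q,F_Q)+\Xi+\frac C\Lambda\le E_\e(U)+\Xi+\frac C\Lambda .
\]

\step{3} Proof of \eqref{eq:limsup} and \eqref{eq:minima}.

\noindent Now take $\ell$ from Lemma~\ref{lem:scale} for $W_\ho$. Since $W_\ho$ is quasiconvex, its cell energy on any cube is $W_\ho$ itself. For $Q\in\calQ_\ell$ let $\zeta_Q\in W_0^{1,p}(Q)$ be optimal for $\nu_\e(Q,F_Q)$ up to $\Lambda^{-1}$, and set $u''=v_\ell+\sum_Q\zeta_Q$. By Poincar\'e's inequality $\|u''-U\|_{L^1(D)}\lesssim\Lambda\ell$. By \eqref{eq:glue}, \eqref{eq:flat} and \eqref{eq:below},
\[
E_\e(u'')\le\sum_{Q\in\calQ_\ell}|Q|\nu_\e(Q,F_Q)+\frac C\Lambda\le\sum_{Q\in\calQ_\ell}|Q|W_\ho(F_Q)+\Xi+\frac C\Lambda\le E_\ho(U)+\Xi+\frac C\Lambda .
\]
By \eqref{eq:growth}, almost minimizers of both problems in \eqref{eq:minima} are bounded in $W^{1,p}(D)$ by a deterministic constant. Applying \eqref{eq:liminf} and \eqref{eq:limsup} to them proves \eqref{eq:minima}.\qed

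\subsection{Proof of Corollary~\ref{cor:fem}}

After rescaling, $f_L$ is the cell energy on $Q_L$ over finite elements of mesh size $1$. As before, $f_L$ is admissible, and \eqref{eq:glue} and \eqref{eq:subadd} hold. Moreover $f^{\rm qc}\le f_L\le f$.

Lemma~\ref{lem:test} holds for $f_L$ as well. In its proof we use as a competitor the Scott--Zhang interpolant $\Pi\psi$ in place of $\psi$. This operator \cite{SZ} preserves affine boundary values and satisfies $\|\nabla\Pi\psi\|_p\lesssim\|\nabla\psi\|_p$ and $\|\nabla(\Pi\psi-\psi)\|_p\lesssim\|\nabla^2\psi\|_p$. The additional error is therefore bounded by the last term of \eqref{eq:recov}.

Steps~1 and~2 of the proof of Theorem~\ref{th:cell} now show that Proposition~\ref{prop:stab} applies to $f_{L_j}$ for some $j$ with $\log L_j\lesssim\Lambda^\kappa$. For $|F|\le1$ and $U\in Fx+W_0^{1,\infty}(Q_1)$ with $|\nabla U|\le\Lambda$, we get
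\[
\int_{Q_1}f(\nabla U)\ge\int_{Q_1}f_{L_j}(\nabla U)\ge f_{L_j}(F)-C\Lambda^{-1}.
\]
By Lemma~\ref{lem:trunc}, $f^{\rm qc}(F)\ge f_{L_j}(F)-C\Lambda^{-\gamma}$. We conclude as for \eqref{eq:syst}.\qed

\section{Proof of the lower bound}

\noindent We prove Theorem~\ref{th:lower} in five steps. The first shows that $W_\ho(0)=0$. The others show that a microstructure of small energy can make only little progress towards the wells on each dyadic scale.

\step{1} Proof that $W_\ho(0)=0$.

\noindent Let $H(z)=W_\ho(\diag z,0)\ge0$. For $z\in\mathcal Z$, the maps $u=(\diag z)x$ and $w_i=z_i\sigma$ have zero energy. Cutting off $w_i$ near $\partial Q_L$ shows that $H=0$ on $\mathcal Z$. The function $H$ is locally Lipschitz. It is also convex in each variable, because quasiconvex functions are rank-one convex \cite{Da}.

Let $s\in(0,1]$, $t\in[0,1]$ and $|y-t\one|\le2s$. Then $H(y-e_i)\lesssim s$, and therefore
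\[
H(y)\le\tfrac s{1+s}H(y-e_i)+\tfrac1{1+s}H(y+se_i)\le Cs^2+H(y+se_i).
\]
Using this for $i=1,2,3$ in turn gives $H(t\one)\le H((t+s)\one)+Cs^2$. With $1/s\in\N$ we obtain $H(0)\le H(\one)+Cs=Cs$. Hence $H(0)=0$.

\step{2} The smallest scale.

\noindent Let $L=2^I$ with $I\ge1$, and let $(u,w)\in H_0^1(Q_L)$ have mean energy at most $\epsilon^2$, where $0<\epsilon\le1$. In the rest of this section, means and norms are taken on $Q_L$ unless another cube is indicated. We have $\|\nabla u\|_2\lesssim1$, and $\|\partial_ju_i\|_2\le\epsilon$ for $j\ne i$. Set $z=(\partial_iu_i)_{i\le3}$. For $0\le k\le I$, let $z^k$ be the function that equals the average of $z$ on each dyadic cube of side $2^k$. Then $z^I=0$. We claim that
\begin{equation}\label{eq:unit}
\|\dist(z^0,\mathcal Z)\|_2\lesssim\epsilon .
\end{equation}
Fix $i$ and a unit cube $Q$, and let $P=\nabla w_i-z_i\nabla\sigma$. Given $j$, pick $l\ne j$, and let $\sigma_\varsigma$ be one of the two components of $\sigma$ that depend on $x_l$. In the sense of distributions,
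\[
\partial_lP_{\varsigma j}-\partial_jP_{\varsigma l}=\sigma_\varsigma'(x_l)\,\partial_jz_i .
\]
We multiply by $\sigma'_\varsigma(x_l)$ and add the two identities. Since the two squares $(\sigma_\varsigma')^2$ sum to $4\pi^2$, we find $\|\nabla z_i\|_{H^{-1}(Q)}\lesssim\|P\|_{L^2(Q)}$. Ne\v cas' inequality $\|z_i-\fint_Qz_i\|_{L^2(Q)}\lesssim\|\nabla z_i\|_{H^{-1}(Q)}$, see \cite{Ne}, yields $\|z-z^0\|_2\lesssim\epsilon$. Since $\|\dist(z,\mathcal Z)\|_2\le\epsilon$, this proves \eqref{eq:unit}.

\step{3} Approximate product structure.

\noindent Let $0\le k<I$, and let $Q$ be a dyadic cube of side $2r=2^{k+1}$. Cut $Q$ into two halves orthogonally to $e_i$, and let $\tilde z_i^k$ equal the average of $z_i$ on each half. For a uniformly distributed point of $Q$, the three components of $\tilde z^k$ are then independent. Each takes two values, possibly equal, with probability $\frac12$, and the mean of $\tilde z^k$ is $z^{k+1}$. We claim that
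\begin{equation}\label{eq:product}
\|z^k-\tilde z^k\|_2\lesssim\epsilon^{1/3}.
\end{equation}
Let $Q'$ and $Q'+re_j$ be two dyadic children of $Q$, with $j\ne i$. The values of $z_i^k$ on them differ by $\fint_{Q'}\partial_i\Delta$, where
\[
\Delta=u_i(\cdot+re_j)-u_i=\int_0^r\partial_ju_i(\cdot+te_j)\,dt .
\]
With a $\theta$-cut-off $\chi$ of $Q'$,
\[
\Big|\fint_{Q'}\partial_i\Delta\Big|\le\Big|\fint_{Q'}(1-\chi)\partial_i\Delta\Big|+\Big|\fint_{Q'}\Delta\,\partial_i\chi\Big|\lesssim\theta^{1/2}\|\nabla u\|_{2,Q}+\theta^{-1}\|\partial_ju_i\|_{2,Q}.
\]
Any two children in the same half are joined by at most $d-1$ such steps. Squaring, averaging over $Q$ and choosing $\theta=\epsilon^{2/3}$ gives \eqref{eq:product}.

\step{4} The two largest components stay close.

\noindent For $y\in\R^3$, let $\gap(y)$ be the largest component minus the second largest one, and set
\[
g(y)=\sum_{i=1}^3\prod_{j\ne i}(y_i-y_j)_+\ \ge\ \gap(y)^2 .
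\]
The function $g$ vanishes on $\mathcal Z$ and satisfies $|g(y)-g(y')|\lesssim(|y|+|y'|)|y-y'|$. It is convex in each variable, since a product of non-negative, non-decreasing convex functions is convex. By Jensen's inequality in one independent variable at a time, and by \eqref{eq:product},
\[
\fint g(z^{k+1})\le\fint g(\tilde z^k)\le\fint g(z^k)+C\epsilon^{1/3}.
\]
By \eqref{eq:unit}, $\fint g(z^0)\lesssim\epsilon$. Hence, for all $k<I$,
\begin{equation}\label{eq:gap}
\fint\gap(\tilde z^k)\le\Big(\fint g(\tilde z^k)\Big)^{1/2}\lesssim I^{1/2}\epsilon^{1/6}.
\end{equation}

\step{5} Conclusion.

\noindent Write $\max y$ for the largest component of $y$. On a cube $Q$ as in Step~3, let $y_i^-\le y_i^+$ be the two values of $\tilde z_i^k$, and assume for definiteness that $y_1^+=\max y^+$. The vector $\tilde z^k$ equals $(y_1^+,y_2^-,y_3^-)$ on at least one eighth of $Q$, and the gap of this vector is at least $\max y^+-\max y^-$. Therefore, on $Q$,
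\[
\fint_Q\max\tilde z^k-\max z^{k+1}\le\max y^+-\max y^-\le8\fint_Q\gap(\tilde z^k).
\]
We average over $Q$, sum over $k$, and use \eqref{eq:product}, \eqref{eq:gap} and $z^I=0$. This gives
\[
\fint\max z^0\lesssim I^{3/2}\epsilon^{1/6}.
\]
On the other hand, $\max y\ge\frac14(1+y_1+y_2+y_3)$ for $y\in\mathcal Z$. Since $z^0$ has mean zero, \eqref{eq:unit} gives $\fint\max z^0\ge\frac14-C\epsilon$. Thus $\epsilon\gtrsim I^{-9}$, that is, $\nu(Q_{2^I},0)\gtrsim I^{-18}$. For general $L\gg1$ we apply \eqref{eq:subadd} with $L'=2^I\in[L^2,2L^2)$.\qed

\appendix
\section{Proofs of the auxiliary lemmas}

\subsection{Proof of Lemma~\ref{lem:test}}

We may assume that $\varphi$ has mean zero. Let $P=K^2L$, and partition $V=Q_{K^3L}$ into $K^d$ cells of side $P$. Let $\chi\in C_c^\infty(V;[0,1])$ equal $1$ on the cells that do not touch $\partial V$, with $|\nabla^k\chi|\lesssim P^{-k}$ for $k=1,2$. Set
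\[
\psi(x)=Fx+\chi(x)P\varphi(x/P),\qquad\Theta=|F|+[\varphi]_K .
\]
By Poincar\'e's inequality, on each cell $\|\nabla\psi\|_p\lesssim\Theta$ and $P\|\nabla^2\psi\|_p\lesssim K\Theta$.

On each cube $Q\subset V$ of the grid $L\Z^d$ we apply \eqref{eq:glue} with the matrix $F_Q=\fint_Q\nabla\psi$. We glue the competitors, let $\iota\downarrow0$ and take expectations. We then replace $W_L(F_Q)$ by $\fint_QW_L(\nabla\psi)$, which produces an error of the same form as in \eqref{eq:glue}. H\"older's and Poincar\'e's inequalities give
\begin{equation}\label{eq:recov}
W_{K^3L}(F)\le\fint_VW_L(\nabla\psi)+C(1+\|\nabla\psi\|_{p,V})^{p-1}L\|\nabla^2\psi\|_{p,V}.
\end{equation}
The last term is $\lesssim K^{-1}\Theta^p$. On the interior cells the mean of $W_L(\nabla\psi)$ equals $\fint_{Q_1}W_L(F+\nabla\varphi)\ge0$. The other cells occupy a fraction $\lesssim K^{-1}$ of $V$, and on them the mean is $\lesssim\Theta^p$.\qed

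\subsection{Proof of Lemma~\ref{lem:trunc}}

Extend $\zeta$ by zero, and let $\omega=|\nabla\zeta|$. For $t>0$, let $D_t\subset D$ be the set where the Hardy--Littlewood maximal function of $\omega$ exceeds $t$. The Lipschitz truncation \cite{AF,DMS} provides $\zeta_t\in W_0^{1,\infty}(D)$ with $|\nabla\zeta_t|\lesssim t$ and $\nabla\zeta_t=\nabla\zeta$ almost everywhere outside $D_t$. Up to a null set $D_t$ contains $\{\omega>t\}$, and $|D_t|\lesssim t^{-1}\int_{\{\omega>t/2\}}\omega$. By \eqref{eq:growth}, for $t\ge1+\|\nabla u_0\|_\infty$,
\[
\int_DW(x,\nabla u_0+\nabla\zeta_t)-\int_DW(x,\nabla u_0+\nabla\zeta)\le\Psi(t):=C_1t^{p-1}\int_{\{\omega>t/2\}}\omega-c_1\int_{\{\omega>t\}}\omega^p .
\]
Let $s=c\sqrt\Lambda\ge2+\|\nabla u_0\|_\infty$, with $c$ so small that $|\nabla u_0+\nabla\zeta_t|\le\Lambda$ for $t\le s^2$. For $\gamma_0\in(0,1]$, Fubini's theorem gives
\[
\int_s^{s^2}t^{\gamma_0-1}\Psi(t)\,dt\le\Big(\frac{2^pC_1}{p-1}-\frac{c_1}{\gamma_0}\Big)\int_D\omega^p\min\{\omega,s^2\}^{\gamma_0}+\frac{c_1}{\gamma_0}s^{\gamma_0}\int_D\omega^p .
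\]
We fix $\gamma_0$ so small that the bracket is negative. Since $\int_s^{s^2}t^{\gamma_0-1}dt=(s^{2\gamma_0}-s^{\gamma_0})/\gamma_0$, there is $t\in[s,s^2]$ with $\Psi(t)\lesssim s^{-\gamma_0}\int\omega^p$. For this $t$ we also have
\[
\int_D|\nabla\zeta_t-\nabla\zeta|\lesssim t|D_t|+\int_{\{\omega>t\}}\omega\lesssim s^{1-p}\int_D\omega^p .
\]
We take $\zeta'=\zeta_t$ and $\gamma=\frac12\min\{\gamma_0,p-1\}$.\qed

\subsection{Proof of Lemma~\ref{lem:scale}}

By \eqref{eq:h}, $\sum_{i\in\Z}h(2^it)\lesssim1$ for all $t>0$. By Plancherel's theorem,
\[
\sum_{\ell\in\calS}\big(\ell^{-2}\|U-U_\ell\|_2^2+\ell^2\|\nabla^2U_\ell\|_2^2\big)\lesssim\Lambda^2 .
\]
So there is $\ell\in\calS$ for which $w=U-U_\ell$ satisfies
\begin{equation}\label{eq:good}
\ell^{-1}\|w\|_2+\ell\|\nabla^2U_\ell\|_2\lesssim\Lambda N^{-1/2}\le\Lambda^{1-(p+1)^2}.
\end{equation}
Since $|\nabla U_\ell-F_Q|^p\le(2\Lambda)^{p-1}|\nabla U_\ell-F_Q|$, Poincar\'e's inequality gives \eqref{eq:flat}.

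For \eqref{eq:below} we use $\chi w$ as a competitor for $\nu(Q,F_Q)$, where $\chi$ is a $\theta$-cut-off of $Q$ and $\theta=\Lambda^{-p-1}$. Outside the boundary layer $F_Q+\nabla(\chi w)=\nabla U+(F_Q-\nabla U_\ell)$, so that
\[
W(x,F_Q+\nabla(\chi w))\le W(x,\nabla U)+C\Lambda^{p-1}|\nabla U_\ell-F_Q| .
\]
In the layer, since $|w|\lesssim\Lambda\ell$,
\[
W(x,F_Q+\nabla(\chi w))\lesssim\Lambda^p+\Big(\frac{|w|}{\theta\ell}\Big)^p\lesssim\Lambda^p+\Lambda^{p-1}\theta^{-p}\frac{|w|}\ell .
\]
We integrate and sum over $Q$, using $W\ge0$, \eqref{eq:flat} and \eqref{eq:good}. The total error is at most
\[
C\big(\Lambda^{-1}+\Lambda^p\theta+\Lambda^{p-(p+1)^2}\theta^{-p}\big)|T|\lesssim\Lambda^{-1}|T| .\qed
\]

\subsection{Proof of Lemma~\ref{lem:avg}}

We may assume that $|F|\le1$, so that $\nu\lesssim1$. Under (Mix), the covariance of the terms indexed by $y$ and $y'$ is $\lesssim(1+|y-y'|)^{-\rho}$. The variance of their average is then $\lesssim k^{-\rho}$.

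Under (SG), let $\nu^\Lambda$ be defined like $\nu$ with the additional constraint $|F+\nabla\zeta|\le\Lambda$. By Lemma~\ref{lem:trunc}, $0\le\nu^\Lambda-\nu\lesssim\Lambda^{-\gamma}$ for $\Lambda\gg1$. Let $X$ be the average of $\nu^\Lambda(ry+Q_r,F)$ over $y$. Changing $W$ in $B_{1/\rho}(z)$ changes $X$ by at most $C\Lambda^p(kr)^{-d}$, and has no effect unless this ball meets $Q_{kr}$. By (SG), $\mathrm{var}[X]\lesssim\Lambda^{2p}(kr)^{-d}$. The quantity to be estimated is thus $\lesssim\Lambda^{-\gamma}+\Lambda^p(kr)^{-d/2}$, and we choose $\Lambda=C(kr)^{d/(4p)}$.\qed

\end{document}
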